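\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title[Sharp displacement bounds for matching with $p$-cost]{Sharp bounds on the displacement in random matching with \texorpdfstring{$p$}{p}-cost}
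\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the matching of two samples of $n$ uniform points in dimension $d\ge3$ which is optimal for the cost $|x-y|^p$. For every $p>1$ we prove that, in units of the interparticle distance, the length of an edge has the sharp tail $\exp(-r^d/C)$, uniformly in $n$. In particular all its moments are bounded, and the longest edge is of order $(\log n)^{1/d}$. The main tool is a large-scale Lipschitz estimate for the Kantorovich potential.
\end{abstract}

\maketitle

\section{Introduction}
Let $d\ge3$, $p>1$ and let $n=L^d$ be a positive integer. Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent and uniformly distributed, either in the cube $[0,L]^d$ or in the torus $\R^d/L\Z^d$. The subject of this paper is the optimal transport problem
\begin{equation}\label{eq:problem}
\cC_n=\min_{\sigma}\frac1n\sum_{i=1}^n\dist(X_i,Y_{\sigma(i)})^p,
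\end{equation}
where $\sigma$ runs over all permutations. Neighbouring points are at distance of order one, and $\E\cC_n$ is known to converge to a finite limit, see \cite{BB,GT}. This controls the $p$-th moment of the edge lengths $r_i=\dist(X_i,Y_{\sigma(i)})$ of an optimal permutation, but it leaves room for many long edges. Our main result determines their tail.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $p>1$. There is $C=C(d,p)$ such that, in the cube and in the torus, for all $n$ and all $r>0$,
\begin{equation}\label{eq:main}
\E\Big[\frac1n\#\{i\colon r_i>r\}\Big]\le C\exp(-r^d/C).
\end{equation}
\end{theorem}

This is optimal. For $r\le L/4$ the ball $B_r(X_i)$ contains none of the $Y_j$ with probability at least $\exp(-Cr^d)$, so that no matching whatsoever has a better tail. The theorem and its proof have the following consequences.

\begin{corollary}\label{cor}
Let $d\ge3$ and $p>1$. With constants depending only on $d$ and $p$:
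\begin{enumerate}
\item[(i)] $\big(\E\frac1n\sum_ir_i^k\big)^{1/k}\le Ck^{1/d}$ for every $k\ge1$, and $\Var\cC_n\le CL^{2-d}$.
\item[(ii)] With probability tending to one, $C^{-1}(\log n)^{1/d}\le\max_ir_i\le C(\log n)^{1/d}$.
\item[(iii)] $|\E\cC_n-\cC_\infty|\le Cn^{-1/C}$, where $\cC_\infty$ is the same for the cube and the torus.
\item[(iv)] Two independent Poisson processes of unit intensity in $\R^d$ admit a translation invariant perfect matching which is cyclically monotone for the cost $|x-y|^p$, and in which the edges longer than $r$ have intensity at most $C\exp(-r^d/C)$.
\end{enumerate}
\end{corollary}

$L^\infty$-bounds on the displacement for the $p$-cost go back to Bouchitt\'e, Jimenez and Rajesh \cite{BJR}. A local version was proved by Goldman and Koch \cite{GK}, who used it to obtain partial regularity away from fixed points. Applied to \eqref{eq:problem}, such bounds lose a power of $L$. D'Achille, Mattesini and Trevisan \cite{DMT} conjectured that the higher moments of the edge length are in fact of the order of the interparticle distance. The best previous result is due to Goldman, Koch and Trevisan \cite{GKT}. Building on the linearisation of \cite{Koch}, they proved on the torus and for $p\ge2$ that the moments in (i) are at most $C_k(\log L)^{1+1/d}$. Part (i) proves the conjecture in both geometries and for all $p>1$. For $p=2$, large-scale regularity and estimates on the displacement were developed in \cite{GHO,GH}, but to our knowledge \eqref{eq:main} is new in that case too.

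By the theorem of Shor and Yukich \cite{SY}, $(\log n)^{1/d}$ is the order of the smallest possible longest edge. Hence (ii) says that the minimiser of \eqref{eq:problem} also solves the minimax problem, up to a constant factor. Concerning (iii), we know only of a one-sided rate \cite{GT}; see also \cite{HW} for the role of boundary conditions. Invariant matchings with the tail in (iv) were constructed in \cite{HPPS}, and cyclically monotone ones in \cite{HJW}. Here both properties hold at once.

Theorem \ref{thm:main} rests on an estimate for the Kantorovich potential $u$ of \eqref{eq:problem}, which is defined in Section \ref{sec:prelim}. An edge ending in a region where $|\nabla u|\le K$ has length at most $K^{1/(p-1)}$.

\begin{theorem}\label{thm:linfty}
Let $d\ge3$ and $p>1$. There is $C=C(d,p)$ such that for all $x_0\in\R^d$, $2\le R\le L$ and $r\ge1$, outside an event of probability at most $CR^C\exp(-r^d/C)$,
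\begin{equation}\label{eq:linfty}
\sup_{B_{R/2}(x_0)}|\nabla u|\le C\Big(\frac1R\osc_{B_R(x_0)}u+r^{p-1}\Big).
\end{equation}
\end{theorem}

The approach of \cite{GKT} is to compare $u$ at every dyadic scale with a solution of the $p'$-Laplace equation. The error in this comparison comes from the discreteness of the points and does not decay with the scale, so it accumulates $\log L$ times. We compare $u$ instead with the minimisers of an effective energy $\int F(\nabla v)$, for which the error is a negative power of the scale. One step then leads from scale $t$ to scale $t^{1-\beta}$, and only $\log\log L$ steps are needed.

The general plan is that of large-scale regularity in homogenisation \cite{AL,AS}. That theory relies on uniform convexity, whereas \eqref{eq:problem} is a linear programme. We obtain the rate from concentration, a union bound and Jensen's inequality; the use of concentration to control a deterministic error is reminiscent of \cite{Alexander}. Strict convexity appears only at the level of $F$. It comes from the fact that one sample can be translated without changing the joint law, much as shear invariance is used for random interfaces, see e.g.\ \cite{OPW}. When $p<2$ the singularity of the cost at fixed points, one of the obstacles pointed out in \cite{GK}, obstructs this argument, and we have to show that very short edges are rare. We do not prove any upper bound on $\nabla^2F$. An integration by parts due to Fonseca and Fusco \cite{FF} allows us to do without it.

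Our results concern large scales. They do not settle the question raised in \cite{GK} of partial regularity near fixed points for H\"older continuous densities. The cases $p=1$ and $d=2$ are not covered either.

Section \ref{sec:prelim} introduces the potential and gathers elementary estimates. The effective energy is constructed in Section \ref{sec:hom}. Theorem \ref{thm:linfty} is proved in Section \ref{sec:linfty}, and Theorem \ref{thm:main} and Corollary \ref{cor} in Section \ref{sec:main}.

\section*{Notation}
We set $q=p/(p-1)$, $\bar q=\max(q,2)$, $c(z)=|z|^p/p$, $H(\xi)=|\xi|^q/q$ and $\kappa=2^{-8}$. The letters $C$ and $\theta$ stand for a large and a small positive constant depending only on $d$ and $p$, which may change from line to line. We write $f\les g$ for $f\le Cg$, and $f\simeq g$ if also $g\les f$. A hypothesis $f\gg1$ (or $f\ll1$) asks that $f$ be large (or small) in terms of $d$ and $p$. We fix a smooth, even probability density $\varphi$ supported in $B_1$, let $\varphi_t=t^{-d}\varphi(\cdot/t)$, and write $v_t=v*\varphi_t$. The set of $1$-Lipschitz functions on $\R^d$ is $\cL$.

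\section{Preliminaries}\label{sec:prelim}
Tile $\R^d$ by the cubes $Lk+[0,L]^d$, $k\in\Z^d$, and copy the points into every tile. In the case of the torus this is done by translations, and in the case of the cube by successive reflections. Let $\mu$ and $\nu$ be the counting measures of the copies of the $X_i$ and of the $Y_j$. They are $2L$-periodic, and $\dist(X_i,Y_j)$ is the least distance between a copy of $X_i$ and a copy of $Y_j$. An optimal permutation lifts to a matching of $\mu$ and $\nu$.

For a function $v$ let
\[
Qv(x)=\inf_{y\in\R^d}\{v(y)+c(y-x)\}.
\]
The map $v\mapsto Qv$ is concave. If $v$ is $K$-Lipschitz, then so is $Qv$, we have $0\le v-Qv\le K^q$, and every minimiser $y$ satisfies $|y-x|^{p-1}\le K$.

By duality there are numbers $\phi_i,\psi_j$ with $\phi_i-\psi_j\le\dist(X_i,Y_j)^p/p$, with equality on the edges of every optimal permutation. We fix a measurable choice, let $\phi=\phi_i$ on the copies of $X_i$, and define
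\[
u(y)=\max_{x\in\spt\mu}\{\phi(x)-c(y-x)\},\qquad\Gamma=\{(x,y)\colon Qu(x)=u(y)+c(y-x)\}.
\]
Then $u$ is periodic and Lipschitz, $\Gamma$ contains the lifted matching, and every $y\in\R^d$ belongs to a pair $(x,y)\in\Gamma$. For such a pair
\begin{equation}\label{eq:touch}
u\ge u(y)+c(y-x)-c(\cdot-x),
\end{equation}
so that $\nabla u(y)=-\nabla c(y-x)$ if $u$ is differentiable at $y$. By periodicity $|y-x|\les L$ on $\Gamma$, and hence $\Lip u\les L^{p-1}$. The next lemma is a simple instance of the argument of \cite{BJR,GK}.

\begin{lemma}\label{lem:short}
Let $(x,y)\in\Gamma$. If $|\nabla u|\le K$ near $y$, then $|y-x|^{p-1}\le K$. If $|\nabla u|\le1$ in $B_C(x)$, then $|y-x|\le1$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:touch}. For the second, let $z=y-x$ and suppose $|z|\ge2$. Let $y'=x+2z/|z|$ and choose $(x',y')\in\Gamma$, so that $|y'-x'|\le1$. Adding the inequalities \eqref{eq:touch} for the two pairs gives $|z|^p\le|y'-x|^p+|y-x'|^p\le2^p+(|z|-1)^p$. Thus $|z|\les1$ in any case, and the first claim applies.
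\end{proof}

Given $1\le M\le L$, to work \emph{in units $M$} means to divide lengths by $M$, masses by $M^d$ and $u$ by $M^p$. We keep the names $\mu,\nu,u$. All of the above remains true, the tiles have side $\Lambda=L/M$, gradients are divided by $M^{p-1}$, and $\mu,\nu$ have unit intensity with atoms of mass $M^{-d}$. We call an event \emph{likely} if it fails with probability at most $C\exp(-M^d/C)$.

\begin{lemma}\label{lem:data}
In units $M$ the following holds, and (a), (b) also hold for $\nu$.
\begin{enumerate}
\item[(a)] If $A$ is a cube of side $1/k$, $k\ge1$, the event $|\mu(A)-|A||\le|A|/k$ is likely, with constants depending also on $k$.
\item[(b)] For $1\le h\le\Lambda$ there is a periodic field $j_h^\mu$ with $\dv j^\mu_h=\mu*\varphi_h-1$ such that, for any given ball or cube $B$, the event $\fint_B|j_h^\mu|\le h^{-1/8}$ is likely.
\item[(c)] If $\Box$ is a cube of side $\ell\in[1,\Lambda]$, then $\E D\les1/M$, where
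\[
D=\ell^{-d}\sup\Big\{\Big|\int_\Box f\,(\mathrm d\mu-\mathrm dx)\Big|+\Big|\int_\Box f\,(\mathrm d\nu-\mathrm dx)\Big|\colon f\in\cL,\ |f|\le\ell\Big\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Claim (a) is Bernstein's inequality. For (b) take $j_h^\mu=\nabla\Delta^{-1}(\mu*\varphi_h-1)$. On the period cell centred at $0$, the mollified gradient of the periodic Green function is $O((h+|x|)^{1-d})$. Hence $j_h^\mu(x)$ is a sum of $n$ independent centred variables of size $\les M^{-d}h^{1-d}$, with total variance $\les M^{-d}h^{2-d}$. For $\lambda=aM^dh^{1/2}$ with $a\ll1$ this gives $\E\exp(\lambda|j_h^\mu(x)|)\les\exp(Ca^2M^d)$. By Jensen's inequality the same bound holds with $\fint_B|j_h^\mu|$ in place of $|j_h^\mu(x)|$, and (b) follows from Markov's inequality.

For (c), subdivide $\Box$ dyadically down to side $\simeq1/M$ and write $f$ as the telescopic sum of its averages. A cube $A$ of side $t$ satisfies $\E|\mu(A)-|A||\les|A|(Mt)^{-d/2}$. Therefore $\E D\les1/M+\sum_tt(Mt)^{-d/2}\les1/M$, because $d\ge3$.
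\end{proof}

We use three classical results. First, a $q$-harmonic function $g$ in $B_R$ satisfies, for some $\alpha=\alpha(d,p)>0$,
\begin{equation}\label{eq:qharm}
\sup_{B_{R/2}}|\nabla g|+R^\alpha[\nabla g]_{C^\alpha(B_{R/2})}\les\Big(\fint_{B_R}|\nabla g|^q\Big)^{1/q},
\end{equation}
see \cite{DiB,Lewis}. Second, a nonnegative supersolution $w$ in $\R^d$ of the $q$-Laplace equation, or of a uniformly elliptic linear equation in divergence form, satisfies the weak Harnack inequality: $(\fint_{B_R}w^{\gamma})^{1/\gamma}$ is bounded by a constant times $\inf_{B_R}w$, with $\gamma>0$ and the constant independent of $R$ \cite{Trudinger}. Third, if $\pi$ is $c$-optimal between two compactly supported measures with densities at most one, then
\begin{equation}\label{eq:mccann}
((1-t)x+ty)_\#\pi\le\mathrm dx\qquad\text{for }0\le t\le1.
\end{equation}
This follows from McCann's displacement convexity of the $L^k$-energies \cite[Proposition 9.3.9]{AGS} by letting $k\to\infty$.

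\section{An effective energy}\label{sec:hom}
Throughout this section we work in units $M$. We fix an integer $h\gg1$ with $h^8\le\Lambda$ and set
\[
\ell=h^3,\qquad s=h^6,\qquad\Box=[0,\ell)^d,\qquad\Box^+=[-\ell,2\ell]^d.
\]
We localise the dual functional $\int v\dd\nu-\int Qv\dd\mu$ by setting
\[
J_A(v)=\int_A(v-v_h)\dd\nu-\int_A(Qv-v_h)\dd\mu.
\]
This is convex in $v$ and does not change when a constant is added to $v$. For $3$-Lipschitz $v$, both integrands are $O(h)$ and depend only on the values of $v$ within distance $h$. For $g\in\cL$ and $t\ge0$ let
\[
m(g,t)=\ell^{-d}\min\{J_\Box(v)\colon v\in\cL,\ |v-g|\le t\text{ in }\Box^+\},\qquad\bar m(g,t)=\E m(g,t).
\]
We omit $t$ when $t=h$. These quantities involve only the points in $\Box$, so $\bar m$ is the same for the cube and the torus. The effective energy density is
\[
F(\xi)=\bar m(\xi\cdot x),\qquad|\xi|\le1.
\]
It depends on $h$, $M$ and $L$. For $|\xi\pm\zeta|\le1$ we write $\Delta_\zeta F(\xi)=\frac12F(\xi+\zeta)+\frac12F(\xi-\zeta)-F(\xi)$.

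\begin{proposition}\label{prop:F}
The function $F$ is convex, and there is $c_0=c_0(d,p)>0$ such that
\begin{align}
|F-H|&\les1/h+1/M,\label{eq:F1}\\
\Delta_\zeta F(\xi)&\ge c_0|\zeta|^{\bar q}-Ch^{-1/2},\label{eq:F2}\\
\Delta_\zeta F(\xi)&\ge c_0|\zeta|^2-Ch^{-1/2}\qquad\text{if }|\xi|\ge\kappa\text{ and }|\zeta|\le1/M.\label{eq:F3}
\end{align}
\end{proposition}

\begin{proof}
We may work on the torus.

\step{Step 1: Continuity of $\bar m$.} With $D$ as in Lemma \ref{lem:data}, every $v\in\cL$ satisfies
\begin{equation}\label{eq:JD}
\ell^{-d}J_\Box(v)=\fint_\Box(v-Qv)+O(D).
\end{equation}
Hence $|\bar m|\les1$. Since $J_\Box$ is convex, $\bar m$ is jointly convex in $(g,t)$, and in particular $F$ is convex. As a function of $t\in[0,\infty)$, $\bar m$ is bounded, convex and nonincreasing, so its slope is $O(1/t)$. Writing $\|\cdot\|$ for the supremum norm on $\Box^+$, we also have
\begin{equation}\label{eq:mono}
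m(g',t+\|g-g'\|)\le m(g,t).
\end{equation}
Together these facts give
\begin{equation}\label{eq:cont}
|\bar m(g,t)-\bar m(g',t')|\les\frac{\|g-g'\|+|t-t'|}h\qquad\text{for }t,t'\ge h/2.
\end{equation}

\step{Step 2: Proof of \eqref{eq:F1}.} The competitor $v=\xi\cdot x$ shows $F\le H$. Let $z_\xi=-\nabla H(\xi)$, so that $H(\xi)=-\xi\cdot z_\xi-c(z_\xi)$ and $|z_\xi|\le1$. Set
\[
G_v(x)=v(x+z_\xi)+c(z_\xi)-Qv(x)\ge0.
\]
If $v\in\cL$ and $\|v-\xi\cdot x\|\le2h$, the average over $\Box$ of $v-v(\cdot+z_\xi)$ equals $-\xi\cdot z_\xi+O(h/\ell)$. Then \eqref{eq:JD} becomes
\begin{equation}\label{eq:gap}
\ell^{-d}J_\Box(v)=H(\xi)+\fint_\Box G_v+O(D+1/h),
\end{equation}
which gives the lower bound on $F$.

\step{Step 3: Translating one sample.} Let $|b|\le1$ and let $\mu^\pm$ be the image of $\mu$ under $x\mapsto x\pm b$. The pairs $(\mu^\pm,\nu)$ have the law of $(\mu,\nu)$. Let $v^\pm$ be minimisers in the definition of $m((\xi\pm\zeta)\cdot x)$ for these pairs. Set $v=(v^++v^-)/2$ and
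\[
\hat v(y)=\min\Big\{v(y)+\sqrt h,\ \min_{y'\in\spt\nu}\big(v(y')+|y-y'|\big)\Big\}.
\]
Then $\hat v\in\cL$, $v\le\hat v\le v+\sqrt h$, and $\hat v=v$ on $\spt\nu$. (The passage from $v$ to $\hat v$ matters only in Step 4.) Let $x+z(x)$ be a minimiser in $Q\hat v(x)$. Using it as a competitor in $Qv^\pm(x\pm b)$ we find
\[
Q\hat v(x)\ge\frac12\sum_\pm Qv^\pm(x\pm b)-\omega(x),\qquad\omega=\frac{c(z+b)+c(z-b)}2-c(z).
\]
Since $|\nabla^2v^\pm_h|\les1/h$, we also have
\[
v_h(x)=\frac12\sum_\pm\big(v_h^\pm(x\pm b)\mp b\cdot\nabla v_h^\pm(x)\big)+O(1/h).
\]
The functions $\sqrt h(\hat v-v)_h$ and $h\nabla v_h^\pm$ are $C$-Lipschitz and bounded by $h$. Therefore
\[
\ell^{-d}\int_\Box(\hat v-v)_h\dd(\nu-\mu)=O(Dh^{-1/2}),\qquad\ell^{-d}\int_\Box\nabla v_h^\pm\dd\mu=\xi\pm\zeta+O\Big(\frac Dh+\frac h\ell\Big).
\]
We insert these four relations into $J_\Box(\hat v)$. The resulting integrals of $Qv^\pm-v^\pm_h$ with respect to $\mu^\pm$ are taken over $\Box\pm b$, and replacing this set by $\Box$ costs $O(h\ell^{d-1})$ in expectation. We arrive at
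\begin{equation}\label{eq:shift}
\E\ell^{-d}J_\Box(\hat v)\le\frac{F(\xi+\zeta)+F(\xi-\zeta)}2-b\cdot\zeta+\E\ell^{-d}\int_\Box\omega\dd\mu+Ch^{-1/2}.
\end{equation}
By \eqref{eq:cont} the left-hand side is at least $\bar m(\xi\cdot x,h+\sqrt h)\ge F(\xi)-Ch^{-1/2}$. As $|z|\le1$, we have $\omega\les|b|^{\min(p,2)}$. Optimising in $b$ proves \eqref{eq:F2}, which contains \eqref{eq:F3} if $p\ge2$.

\step{Step 4: Short edges.} Let $p<2$, $|\xi|\ge\kappa$ and $|\zeta|,|b|\le1/M$. We may assume $h\ge M^2$, since otherwise \eqref{eq:F3} follows from convexity. It suffices to show
\begin{equation}\label{eq:omega}
\E\ell^{-d}\int_\Box\omega\dd\mu\les|b|^2+1/h,
\end{equation}
and then to take for $b$ a small multiple of $\zeta$ in \eqref{eq:shift}. We will use $\omega\les\min(1,|b|^2|z|^{p-2})$. From \eqref{eq:gap}, \eqref{eq:shift}, $F\le H$ and $\omega\les|b|^p$ we know that
\begin{equation}\label{eq:Gsmall}
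\E\fint_\Box G_{\hat v}\les1/M.
\end{equation}

We claim that there is $\eta=\eta(d,p)\in(0,1)$ such that $|z(x)|\ge\eta$ whenever $G_{\hat v}\le\eta$ in $B_3(x)$. Otherwise compactness yields $w\in\cL$ and $\kappa\le|\xi|\le1$ such that $G_w=0$ in $B_3$ and $w+c$ has a minimum at $0$. The first property says that at every point of $B_2$, $w$ is touched from below by a $C^1$ function with gradient $-\nabla c(z_\xi)=\xi$. So $w$ is affine in $B_2$ with slope $\xi\ne0$, which contradicts the second property.

Call a unit cube $a+[0,1)^d\subset\Box$, $a\in\Z^d$, bad if it contains a point with $|z(x)|<\eta$. Since $G_{\hat v}$ is $2$-Lipschitz, the number $N$ of bad cubes is $\les\int_\Box G_{\hat v}+\ell^{d-1}$. Thus $\E N\les\ell^d/M$ by \eqref{eq:Gsmall}.

The points $x\in\Box$ with $\dist(x,\spt\nu)\ge\sqrt h/2-1$ have expected $\mu$-mass $\les\ell^d/h$. For any other $x$, the point $y=x+z(x)$ satisfies $\hat v(y)=v(y')+|y-y'|$ for some $y'\in\spt\nu$. Then $y$ minimises $|\cdot-y'|+c(\cdot-x)$, so that $y=y'$ or $|z(x)|=1$. The contribution of these points to $\int_\Box\omega\dd\mu$ is therefore $\les|b|^2(\mu(\Box)+\sum_{a\text{ bad}}Z_a)$, where
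\[
Z_a=\int_{a+[0,1)^d}\Big(M^{2-p}+\sum_{y\in\spt\nu,\ |y-x|\le1/M}|y-x|^{p-2}\Big)\dd\mu(x).
\]
Because $2(2-p)<2<d$, the kernel is square integrable. Expanding the sum over pairs of points gives $\E Z_a\les M^{2-p}$ and $\Var Z_a\les M^{2(2-p)-d}\le1$. Hence
\[
\E\sum_{a\text{ bad}}Z_a\les M^{2-p}\,\E N+\sum_a\E|Z_a-\E Z_a|\les\ell^d,
\]
and \eqref{eq:omega} follows.
\end{proof}

We now show that $u$, once mollified, almost minimises the effective energy. In contrast to \eqref{eq:F1}, the error tends to zero as $h\to\infty$ for fixed $M$.

\begin{proposition}\label{prop:hom}
Let $B_\rho$ be a ball of radius $\rho\ge h^8$, with arbitrary centre. Outside an event of probability at most $C\rho^d\exp(-M^d/C)$ the following holds. If $|\nabla u|\le1$ in $B_{2\rho}$, then for every $1$-Lipschitz $w$ with $w=u_s$ on $\partial B_\rho$,
\begin{equation}\label{eq:hom}
\fint_{B_\rho}F(\nabla u_s)-Ch^{-1/8}\le\frac{J_{B_\rho}(u)}{|B_\rho|}\le\fint_{B_\rho}F(\nabla w)+Ch^{-1/8}.
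\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: Uniform concentration.} We claim that the event
\begin{equation}\label{eq:conc}
|m(g)-\bar m(g)|\les h^{-1/8}\qquad\text{for all }g\in\cL
\end{equation}
is likely. Fix $g$ and $t$. Moving one of the $2n$ points changes $m(g,t)$ by $O(h(M\ell)^{-d})$, and does not change it if the point stays outside $\Box$. Each point lies in $\Box$ with probability $(M\ell)^d/n$. So the martingale obtained by revealing the points one by one has increments $O(h(M\ell)^{-d})$ and total conditional variance $O(h^2(M\ell)^{-d})$. Bernstein's inequality for martingales \cite{Freedman} gives
\[
\PP\big[|m(g,t)-\bar m(g,t)|>h^{-1/8}\big]\le2\exp(-M^d\ell^dh^{-9/4}/C).
\]
Let $\tau=h^{7/8}$. Modulo constants, $\cL$ has a $\tau$-net for $\|\cdot\|$ with at most $\exp(C\ell^dh^{-7d/8})$ elements. Since $7d/8>9/4$, it is likely that $|m(g',h\pm\tau)-\bar m(g',h\pm\tau)|\le h^{-1/8}$ for all $g'$ in the net. If $\|g-g'\|\le\tau$, then $m(g',h+\tau)\le m(g)\le m(g',h-\tau)$ by \eqref{eq:mono}. Now \eqref{eq:cont} yields \eqref{eq:conc}.

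Call a cell $a+\Box$, $a\in\Z^d$, good if it is contained in $B_\rho$ and in a single tile. From now on we assume that the translate of \eqref{eq:conc} holds for every good cell, that every unit lattice cube meeting $B_{2\rho}$ has $(\mu+\nu)$-mass at most $4$, and that $\fint_{B_{2\rho}}|j_h^\mu|+|j_h^\nu|\le2h^{-1/8}$. By Lemma \ref{lem:data}, the excluded event has the stated probability.

\step{Step 2: Local minimality.} Replace $u$ outside $B_{2\rho}$ by a $1$-Lipschitz extension. By Lemma \ref{lem:short}, every edge $(x,y)$ with an endpoint in $B_{3\rho/2}$ still satisfies $u(y)-Qu(x)=-c(y-x)$. On the other hand $v(y)-Qv(x)\ge-c(y-x)$ for every $v$. Thus, if $v$ is $3$-Lipschitz and equals $u$ outside $B_{\rho+s}$, summing over the edges gives $\int(v-u)\dd\nu\ge\int(Qv-Qu)\dd\mu$. For every bounded $A\supset B_{\rho+2s}$ it follows that
\begin{equation}\label{eq:locmin}
J_A(u)-J_A(v)\le\int(v-u)_h\dd(\nu-\mu)=\int\nabla(v-u)\cdot(j_h^\mu-j_h^\nu)\les h^{-1/8}\rho^d.
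\end{equation}

\step{Step 3: Gluing.} Extend $w$ by $u_s$ outside $B_\rho$ and let $g=w_s\in\cL$, so that $|g-u|\le2s$ outside $B_\rho$. Fix a grid $a_0+\ell\Z^d$ with $a_0\in\Z^d$. For each good cell $a+\Box$ of this grid, let $v^a$ be a minimiser of the translated cell problem with datum $g$. We define $v$ as follows. In a good cell,
\[
v=g+\chi(v^a-g),\qquad\chi=\min\{1,\dist(\cdot,\partial(a+\Box))/h\}.
\]
In the rest of $B_\rho$ we set $v=g$, outside $B_{\rho+s}$ we set $v=u$, and in between we interpolate with a cut-off of slope $1/s$. Then $v$ is $3$-Lipschitz. The integrands of $J_{a+\Box}(v)$ and $J_{a+\Box}(v^a)$ agree except within distance $2h$ of the boundary of the cell. So these two quantities differ by $O(h^2\ell^{d-1})=O(\ell^d/h)$. By \eqref{eq:conc}, applied to $g$ and to $u$, every good cell satisfies
\[
\ell^{-d}J_{a+\Box}(v)\le\bar m(g(a+\cdot))+Ch^{-1/8},\qquad\ell^{-d}J_{a+\Box}(u)\ge\bar m(u(a+\cdot))-Ch^{-1/8}.
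\]
The part of $B_{\rho+2s}$ not covered by good cells has volume $\les\rho^d(s/\rho+\ell/\Lambda)\les\rho^d/h^2$, and so does its unit neighbourhood. It therefore contributes $O(\rho^d/h)$ to $J(u)$ and to $J(v)$. We sum over the cells, use \eqref{eq:locmin}, and average over $a_0\in\Box\cap\Z^d$. By \eqref{eq:cont} and $|\bar m|\les1$, averages over $a\in\Z^d$ may be replaced by integrals at the cost of $O(1/h)$. This gives
\begin{equation}\label{eq:sandwich}
\fint_{B_\rho}\bar m(u(x+\cdot))\dd x-Ch^{-1/8}\le\frac{J_{B_\rho}(u)}{|B_\rho|}\le\fint_{B_\rho}\bar m(g(x+\cdot))\dd x+Ch^{-1/8}.
\end{equation}

\step{Step 4: Jensen's inequality.} Since $|\nabla^2u_s|\les1/s=\ell^{-2}$, the function $u_s(x+\cdot)$ is within $O(1)$ of its tangent plane on $\Box^+$. The convexity of $\bar m$ and \eqref{eq:cont} give
\[
\int\bar m(u(x+y+\cdot))\varphi_s(y)\dd y\ge\bar m(u_s(x+\cdot))\ge F(\nabla u_s(x))-C/h.
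\]
In the same way $\bar m(g(x+\cdot))\le F(\nabla w_s(x))+C/h\le(F(\nabla w))_s(x)+C/h$. Mollifying a bounded function changes its average over $B_\rho$ by $O(s/\rho)$. Hence \eqref{eq:sandwich} implies \eqref{eq:hom}.
\end{proof}

\section{\texorpdfstring{$L^\infty$}{L-infinity}-bounds}\label{sec:linfty}
The proof of Theorem \ref{thm:linfty} needs two deterministic lemmas. The first handles scales much larger than the length of the edges. It concerns the truncated slope
\[
S_w(t)=\max\Big\{2\kappa,\ \frac1t\sup_{B_t}|w-w(0)|\Big\}.
\]

\begin{lemma}\label{lem:pde}
Let $\e,\delta\in(0,1]$ and let $F$ be convex on $\overline{B_1}$, with $|F-H|\le\delta$. Let $w$ be $\frac14$-Lipschitz, and assume that $\fint_{B_1}F(\nabla w)\le\fint_{B_1}F(\nabla w')+\e$ for every $1$-Lipschitz $w'$ with $w'=w$ on $\partial B_1$. Then
\begin{equation}\label{eq:pde}
S_w(t')\le S_w(t)+C(t+\delta)^\theta+C\e^\theta/t'\qquad\text{for }t/2\le t'\le t\le1/4.
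\end{equation}
If in addition $\Delta_\zeta F(\xi)\ge c_0|\zeta|^2-\e$ for $|\xi|\ge\kappa$ and $|\zeta|\le\e^{1/10}$, then the same inequality holds for all $0<t'\le t\le1/4$.
\end{lemma}

\begin{proof}
Since $S_w\le1/4$, we may assume $\e,\delta,t\ll1$. We normalise $w(0)=0$.

\step{Step 1: Smoothing $F$.} Let $\tau=\e^{1/10}$ and $\tilde F=F*\varphi_\tau+\tau|\xi|^2$ on $B_{3/4}$. Being convex and bounded, $F$ is $C$-Lipschitz on $B_{7/8}$, so $|\tilde F-F|\les\tau$. Hence $w$ almost minimises $\int\tilde F$, with error $C\tau$, among $\frac12$-Lipschitz competitors. Replacing $\delta$ by $\delta+C\tau$ does not affect \eqref{eq:pde}, and after doing so $|\tilde F-H|\le\delta$. Since $\tilde F$ is convex and $\nabla H$ is H\"older continuous,
\begin{equation}\label{eq:DF}
|\nabla\tilde F-\nabla H|\les\delta^\theta\qquad\text{in }B_{1/2}.
\end{equation}
Under the additional assumption, we expand $\Delta_\zeta\tilde F(\xi)$ for $|\zeta|=\tau^3$ and use $|\nabla^4\tilde F|\les\tau^{-4}$. This gives $\frac12\tau^6\nabla^2\tilde F(\xi)\ge(c_0\tau^6-\tau^{10}-C\tau^8)\mathrm{Id}$, and hence
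\begin{equation}\label{eq:D2F}
\nabla^2\tilde F(\xi)\ge c_0\mathrm{Id}\qquad\text{for }2\kappa\le|\xi|\le1/2.
\end{equation}

\step{Step 2: Passing to an equation.} Extend $w|_{B_1}$ to a $\frac14$-Lipschitz function supported in $\overline{B_2}$, and view it as a function on a torus of side $10$. Let $\lambda=\tau^{-1/(2d)}$, and let $\bar w$ minimise $\int\tilde F(\nabla v)+\frac\lambda2(v-w)^2$ among $\frac12$-Lipschitz functions $v$ on this torus. The map $w\mapsto\bar w$ preserves order, as one sees by testing with the maximum and the minimum of two minimisers. It also commutes with translations and with adding constants. Therefore $\bar w$ is $\frac14$-Lipschitz and $\psi=\bar w-w$ satisfies $|\psi|\le1$. The constraint is not active, so that
\begin{equation}\label{eq:EL}
\dv\nabla\tilde F(\nabla\bar w)=f,\qquad f=\lambda\psi.
\end{equation}
Let $\chi$ be a cut-off function for $B_{3/4}$ in $B_1$, and let $w'=w+a\chi^{2d}\psi^{2d-1}$ with $0<a\ll1$. Then $\nabla w'=\nabla w+\gamma\nabla\psi+V$, where $0\le\gamma\le1$ and $|V|\les a|\chi\psi|^{2d-1}$. Using convexity twice,
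\[
\tilde F(\nabla w')-\tilde F(\nabla w)\le\gamma\nabla\tilde F(\nabla\bar w)\cdot\nabla\psi+C|V|\le\nabla\tilde F(\nabla\bar w)\cdot\nabla(w'-w)+C|V|.
\]
We integrate, use \eqref{eq:EL} and the almost minimality of $w$, and multiply by $\lambda^{2d-1}$. The result is $\int|\chi f|^{2d}\les1+\int|\chi f|^{2d-1}$. As $\psi=f/\lambda$ is Lipschitz, we conclude that
\begin{equation}\label{eq:f}
\|f\|_{L^{2d}(B_{3/4})}\les1\qquad\text{and}\qquad\sup_{B_{1/2}}|\bar w-w|\les\e^\theta.
\end{equation}

\step{Step 3: Proof of \eqref{eq:pde}.} For $2t\le\varrho\le1/2$, let $g$ be $q$-harmonic in $B_\varrho$ with the boundary values of $\bar w$. Then $\fint_{B_\varrho}|\nabla g|^q\le1$ and $|g-\bar w|\le\varrho$. Testing both equations with $\bar w-g$, and using \eqref{eq:DF} and \eqref{eq:f}, we get
\[
\fint_{B_\varrho}(\nabla H(\nabla\bar w)-\nabla H(\nabla g))\cdot(\nabla\bar w-\nabla g)\les\delta^\theta+\varrho^{1/2}.
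\]
Hence $\fint_{B_\varrho}|\nabla\bar w-\nabla g|\les(\varrho+\delta)^\theta$. With $\xi=\fint_{B_t}\nabla\bar w$, estimate \eqref{eq:qharm} gives $\fint_{B_t}|\nabla\bar w-\xi|\les(t/\varrho)^\alpha+(\varrho/t)^d(\varrho+\delta)^\theta$. We choose for $t/\varrho$ a sufficiently small power of $t+\delta$. By Morrey's inequality and $|\nabla\bar w|\le1$ we then have
\begin{equation}\label{eq:flat}
\fint_{B_t}|\nabla\bar w-\xi|+\frac1t\sup_{B_t}|\bar w-\bar w(0)-\xi\cdot x|\les(t+\delta)^\theta.
\end{equation}
Together with \eqref{eq:f}, this gives
\begin{equation}\label{eq:xi}
|\xi|\le S_w(t)+C(t+\delta)^\theta+C\e^\theta/t,
\end{equation}
and then \eqref{eq:pde}.

\step{Step 4: De Giorgi iteration.} Suppose \eqref{eq:D2F} holds. In view of \eqref{eq:f} and \eqref{eq:xi}, the last assertion of the lemma follows from
\begin{equation}\label{eq:DG}
\sup_{B_{t/2}}|\nabla\bar w|\le\max(|\xi|,2\kappa)+C(t+\delta)^\theta.
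\end{equation}
We rescale $B_t$ to $B_1$ keeping gradients unchanged, which decreases $\|f\|_{L^{2d}}$. Since $\tilde F$ is smooth and uniformly convex, $\bar w\in W^{2,2}$. For $|e|=1$ and $k\ge2\kappa$ let $v=(\partial_e\bar w-k)_+\le1$. We differentiate \eqref{eq:EL} in the direction $e$ and test with $\chi^2v$, where $\chi$ is a cut-off. As in \cite{FF}, we integrate the cross term by parts:
\[
\int\chi^2\nabla^2\tilde F(\nabla\bar w)\nabla v\cdot\nabla v=\int\nabla\tilde F(\nabla\bar w)\cdot\partial_e(v\nabla\chi^2)+\int f\partial_e(\chi^2v).
\]
On $A=\{v>0\}\cap\spt\chi$ we may use \eqref{eq:D2F}. Since $|\nabla\tilde F|\les1$, Young's and H\"older's inequalities yield $\int|\nabla(\chi v)|^2\les\|\chi\|_{C^2}^2|A|^{1-1/d}$. For $\omega>0$ let
\[
k_i=\max(|\xi|,2\kappa)+(2-2^{-i})\omega,\qquad A_i=\{\partial_e\bar w>k_i\}\cap B_{(1+2^{-i})/2}.
\]
By Sobolev's inequality, $|A_{i+1}|^{1-2/d}\le C^{i+1}\omega^{-2}|A_i|^{1-1/d}$. Hence $|A_i|\to0$ provided $|A_0|\le\omega^C/C$. By \eqref{eq:flat} we have $|A_0|\les(t+\delta)^\theta/\omega$, so we may take $\omega=C(t+\delta)^\theta$ with a smaller $\theta$. This proves \eqref{eq:DG}.
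\end{proof}

The second lemma handles scales comparable to the length of the edges.

\begin{lemma}\label{lem:liouville}
For every $T\ge1$ there is $k=k(T,d,p)\ge T$ with the following property, in any units $M$. Suppose that $|\nabla u|\le1$ in $B_k(a)$, and that $|\mu(A)-|A||\le|A|/k$ and $|\nu(A)-|A||\le|A|/k$ for all cubes $A$ of the grid $\frac1k\Z^d$ which meet $B_k(a)$. Then there is $\xi\in\R^d$ such that $|\nabla u-\xi|\le\kappa$ at every point of differentiability in $B_T(a)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Compactness.} Consider a sequence of counterexamples with $k\to\infty$, normalised so that $a=0$ and $u(0)=0$. Along a subsequence the potentials converge locally uniformly to some $u\in\cL$. By Lemma \ref{lem:short} their transforms converge to $Qu$, and the matchings converge vaguely to a measure $\pi$ whose marginals are both the Lebesgue measure. Limits of pairs in $\Gamma$ satisfy $Qu(x)=u(y)+c(y-x)$. It is enough to show that $u$ is affine. Indeed, if $\xi$ is its slope, all such limit pairs then satisfy $-\nabla c(y-x)=\xi$, which contradicts the choice of the sequence.

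\step{Step 2: Sub- and superharmonicity.} For $\pi$-a.e.\ $(x,y)$ we have
\[
x-y=\nabla H(\nabla Qu(x))=\nabla H(\nabla u(y)).
\]
The restrictions of $\pi$ to compact sets are optimal by duality, so $\pi$ satisfies \eqref{eq:mccann}, with equality at $t=0$ and $t=1$. We test with a nonnegative smooth function and differentiate at these two times. This shows that $Qu$ is $q$-superharmonic and that $u$ is $q$-subharmonic.

Since $Qu\le u\le Qu+1$, the $q$-harmonic function $g_R$ in $B_R$ with the boundary values of $u$ satisfies $u\le g_R\le u+1$. By \eqref{eq:qharm}, $g_R$ converges to an affine function along a sequence $R\to\infty$. Thus $\bar u=u-\xi\cdot x$ is bounded for some $|\xi|\le1$.

\step{Step 3: Conclusion.} Let $\bar\phi=Qu-\xi\cdot x+H(\xi)$, that is,
\[
\bar\phi(x)=\min_{|z|\le1}\{\bar u(x+z)+c(z)+\xi\cdot z+H(\xi)\}.
\]
The function $c(z)+\xi\cdot z+H(\xi)$ has minimum zero. Hence $\inf\bar\phi=\inf\bar u$ and $\bar\phi(x)\ge\inf_{B_1(x)}\bar u$. The functions $\sup\bar u-\bar u$ and $\bar\phi-\inf\bar u$ are nonnegative supersolutions with infimum zero. If $\xi=0$, this refers to the $q$-Laplace equation. If $\xi\ne0$, it refers to linear equations with coefficients of the form $\int_0^1\nabla^2H(\xi+t\eta)\dd t$ with $|\eta|\le2$, which are uniformly elliptic. By the weak Harnack inequality, the average over $B_R$ of a small power of their sum tends to zero. As both are Lipschitz, there are points $x_j$ such that both tend to zero uniformly on $B_1(x_j)$. Therefore
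\[
\inf\bar u=\lim_j\bar\phi(x_j)\ge\lim_j\inf_{B_1(x_j)}\bar u=\sup\bar u.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linfty}]
We may assume $r\gg1$ and $\log R\le r^d$, since otherwise the bound on the probability exceeds one. Let $T\gg1$ be the constant fixed in Step 3 and let $k$ be given by Lemma \ref{lem:liouville}.

\step{Step 1: The exceptional event.} Consider all $M\in[r,R]$ such that $M^{p-1}$ is a power of $2$. In units $M$, we require the mass bounds of Lemma \ref{lem:liouville} for all cubes meeting the image of $B_R(x_0)$. We also require the conclusion of Proposition \ref{prop:hom} in $B_{h^8}(a)$, for all $a\in\Z^d$ in this image and all integers $h\gg1$ with $h^8\le R/M$. By a union bound, these requirements fail with probability at most $CR^C\exp(-r^d/C)$.

\step{Step 2: Choice of a point and of units.} Let $y_0$ be a point of differentiability at which $\dist(y,\partial B_R(x_0))|\nabla u(y)|$ is at least half of its supremum over $B_R(x_0)$, and let $R_0=\dist(y_0,\partial B_R(x_0))$. It suffices to show
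\[
R_0|\nabla u(y_0)|\les\osc_{B_R(x_0)}u+Rr^{p-1}.
\]
Choose $M$ such that $M^{p-1}$ is a power of $2$ and $16|\nabla u(y_0)|\le M^{p-1}<32|\nabla u(y_0)|$. If $M<r$ we are done. Otherwise we rescale by $M$ and set $\rho=R_0/(4M)$. Then
\[
|\nabla u|\le1/4\quad\text{in }B_{2\rho}(y_0),\qquad|\nabla u(y_0)|\ge8\kappa,
\]
and the claim reduces to
\begin{equation}\label{eq:goal}
\osc_{B_{2\rho}(y_0)}u\ges\rho.
\end{equation}
Let $(x,y_0)\in\Gamma$, so that $|y_0-x|\simeq1$. Moving from $y_0$ towards $x$ in \eqref{eq:touch}, we see that the left-hand side of \eqref{eq:goal} is $\ges\min(\rho,1)$. We may therefore assume $\rho\ge\max(k,T^2)$, and in particular $M\le R$.

Choose $a\in\Z^d$ with $|a-y_0|\le\sqrt d$ and write $S=S_{u(a+\cdot)}$. The vector $\xi$ of Lemma \ref{lem:liouville} satisfies $|\xi|\ge7\kappa$, and so
\begin{equation}\label{eq:bottom}
S(T)\ge6\kappa.
\end{equation}

\step{Step 3: Iteration.} Let $\varrho=h^8\le\rho/2$ with $h\gg1$. By Propositions \ref{prop:F} and \ref{prop:hom}, Lemma \ref{lem:pde} applies to $w=u_s(a+\varrho\,\cdot)/\varrho$, with $\e=Ch^{-1/8}$ and $\delta=C(1/h+1/M)$. By \eqref{eq:F3}, its additional assumption holds if $\varrho\ge M^{1000}$. Since $|u-u_s|\le\varrho/h^2$, we obtain
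\[
S(t')\le S(t)+C\Big(\frac t\varrho+\frac1M\Big)^\theta+C\frac{\varrho^{1-\theta}}{t'}
\]
for $t/2\le t'\le t\le\varrho/4$, and for all $0<t'\le t\le\varrho/4$ if $\varrho\ge M^{1000}$. We freeze this value of $\theta$ and set $\beta=\theta^2/4$. Given $t\in[T,\rho/T]$, we choose $\varrho\simeq\min(t^{1+\theta/2},\rho)$. Then
\begin{equation}\label{eq:onestep}
S(t')\le S(t)+C\big(t^{-\beta}+(t/\rho)^\beta+M^{-\beta}\big)
\end{equation}
holds for $t'\in[t/2,t]$, and for $t'\in[t^{1-\beta},t]$ if $t\ge M^{1000}$.

We descend from $t=\rho/T$ to $t=T$, by steps $t\mapsto t^{1-\beta}$ while $t\ge M^{1000}$ and by halving afterwards. Because $\log\rho\le r^d\le M^d$, the number of steps is $\les\log\log\rho+\log M\les\log M$. Each step but the last at least halves $t$, so the first two error terms in \eqref{eq:onestep} sum geometrically. Thus
\[
S(T)\le S(\rho/T)+CT^{-\beta}+CM^{-\beta}\log M\le S(\rho/T)+2\kappa,
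\]
once $T$ and $r$ are large enough. By \eqref{eq:bottom} we get $S(\rho/T)\ge4\kappa$, which implies \eqref{eq:goal}.
\end{proof}

\section{Main argument}\label{sec:main}
It remains to control the oscillation in \eqref{eq:linfty}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $r_i\les L$, we may assume $L\gg1$.

\step{Step 1: The largest scale.} We claim that for $r\ge1$,
\begin{equation}\label{eq:global}
\PP\big[\Lip u>Cr^{p-1}\big]\le CL^C\exp(-r^d/C).
\end{equation}
Since $\Lip u\les L^{p-1}$, we may assume $r\le L$. We work in units $M=r$, let $K=\Lip u$, and assume $K\ge1$. All averages in this step are over a period cell. By Lemma \ref{lem:data}(b) with $h=1$, it is likely that every periodic $f$ satisfies
\[
\Big|\fint f\,(\mathrm d\mu-\mathrm dx)\Big|+\Big|\fint f\,(\mathrm d\nu-\mathrm dx)\Big|\les\Lip f.
\]
The quantity $\fint u\dd\nu-\fint Qu\dd\mu$ is minus the cost, hence nonpositive. It follows that $\fint(u-Qu)\les K$. For every $z$ we have $(u-u(\cdot+z))_+\le u-Qu+c(z)$, and therefore
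\[
\fint|u-u(\cdot+z)|=2\fint(u-u(\cdot+z))_+\les K\qquad\text{for }|z|\le K^{1/p}.
\]
Since $K^{1/p}\le K^{q-1}\les\Lambda$, every vector in the period cell is a sum of $O(\Lambda K^{-1/p})$ such vectors. Hence $\fint|u-\fint u|\les\Lambda K^{1-1/p}$, and interpolation with the Lipschitz bound gives $\osc u\les\Lambda K^{1-\theta}$. Theorem \ref{thm:linfty}, applied with $R=L$ in boundedly many balls, now yields $K\les K^{1-\theta}+1$. This proves \eqref{eq:global}.

\step{Step 2: A consequence of Proposition \ref{prop:hom}.} In the setting of that proposition and outside its exceptional event, suppose that $|\nabla u|\le1/4$ in $B_{2\rho}$ and $\osc_{B_{2\rho}}u\le\eta\rho$. We claim that
\begin{equation}\label{eq:energy}
\Big|\frac{J_{B_\rho}(u)}{|B_\rho|}-F(0)\Big|+\fint_{B_\rho}|\nabla u_s|^{\bar q}\les\eta+h^{-1/8}.
\end{equation}
Let $w$ be the median of the constant $\fint_{B_\rho}u_s$ and the two functions $u_s\pm\frac12\dist(\cdot,\partial B_\rho)$. It is admissible in \eqref{eq:hom} and constant outside a layer of width $2\eta\rho$, so $\fint_{B_\rho}F(\nabla w)\le F(0)+C\eta$. Moreover $|\fint_{B_\rho}\nabla u_s|\les\eta$. By Jensen's inequality, the averages of $F(\nabla u_s)$ and of $F(\nabla u_s/2)$ are thus at least $F(0)-C\eta$. Now \eqref{eq:energy} follows from \eqref{eq:hom} and from \eqref{eq:F2} with $\xi=\zeta=\nabla u_s/2$.

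\step{Step 3: Sublinear growth of the potential.} We return to the original units. Let $O$ be uniformly distributed in $[0,2L]^d$ and independent of the points. Set
\[
\gamma=\frac1{192\,d\,\bar q},\qquad\beta=\frac\gamma4,\qquad\vartheta=96\beta,\qquad R_j=L^{2\vartheta^j},
\]
and note that $\vartheta\le1/4$. Let $\mathcal H(R)$ be the event
\[
\osc_{B_R(O)}u\le R^{1-\beta}\qquad\text{and}\qquad\sup_{B_R(O)}|\nabla u|\le(\log R)^{p-1}.
\]
We show by induction on $j$ that
\begin{equation}\label{eq:sublinear}
\PP[\mathcal H(R_j)]\ge1-R_j^{-\beta}\qquad\text{as long as }R_j\gg1.
\end{equation}
For $j=0$ this follows from \eqref{eq:global}, with $r$ a small multiple of $\log L$, and from periodicity.

Assume \eqref{eq:sublinear} for $R=R_j$, and let $R'=R_{j+1}=R^\vartheta\le L^{1/2}$. Take
\[
M=4^{q-1}\log R,\qquad\rho=\frac R{2M},\qquad h=\lfloor(R')^{1/12}\rfloor.
\]
Then $h^8\le\min(\rho,\Lambda)$, and the exceptional event of Proposition \ref{prop:hom} for the ball centred at $O/M$ has probability at most $1/R$. Outside it and on $\mathcal H(R)$, Step 2 applies with $\eta=2R^{-\beta}=2(R')^{-1/96}$. In units $M$ we obtain $\fint_{B_\rho}|\nabla u_s|\les(R')^{-2d\gamma}$. By Morrey's inequality and $|\nabla u_s|\le1$,
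\[
\osc_{B_t(x)}u\les t\Big(\fint_{B_t(x)}|\nabla u_s|\Big)^{\frac1{2d}}+s.
\]
We take $t=2R'/M$, average over $x\in B_{\rho/2}$, and use $s\le(R')^{1/2}$. In the original units this reads
\[
\fint_{B_{R/4}}\osc_{B_{2R'}(O+x)}u\dd x\le CM^p(R')^{1-\gamma}\le(R')^{1-3\beta}.
\]
Modulo the period, $O+x$ has the same law as $O$. So Markov's inequality gives
\[
\PP\Big[\osc_{B_{2R'}(O)}u>(R')^{1-\beta}\Big]\le(R')^{-2\beta}+R^{-\beta}+R^{-1}.
\]
We then apply Theorem \ref{thm:linfty} in $B_{2R'}(O)$, with $r$ a small multiple of $\log R'$. This gives the gradient bound in $\mathcal H(R')$ outside a further event of probability at most $1/R'$. The sum of these probabilities is at most $(R')^{-\beta}$, which completes the induction.

\step{Step 4: Conclusion.} We claim that for $r\gg1$,
\begin{equation}\label{eq:tail}
\PP\Big[\sup_{B_1(O)}|\nabla u|>Cr^{p-1}\Big]\le C\exp(-r^d/C).
\end{equation}
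Fix $0<a\ll1$. If $ar^d\ge2\log L$, this follows from \eqref{eq:global}. Otherwise there is $j\ge1$ with $\vartheta ar^d\le\log R_j\le ar^d$. By \eqref{eq:sublinear} and Theorem \ref{thm:linfty} in $B_{R_j}(O)$, the probability in \eqref{eq:tail} is at most $R_j^{-\beta}+CR_j^C\exp(-r^d/C)$, and the claim follows.

The expectation of $\frac1n\#\{i\colon r_i>Cr\}$ equals $|B_1|^{-1}$ times the expected number of edges $(x,y)$ with $y\in B_1(O)$ and $|y-x|>Cr$. By Lemma \ref{lem:short}, such edges exist only on the event in \eqref{eq:tail}. Since $\E[\nu(B_1(O))^2]\les1$, the Cauchy--Schwarz inequality gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The moment bound follows by integrating \eqref{eq:main}. As a function of the $2n$ points, $\cC_n$ is Lipschitz, with $|\nabla\cC_n|^2\les n^{-2}\sum_ir_i^{2p-2}$ almost everywhere. As in \cite{DMT,GKT}, the Poincar\'e inequality on the product space, whose constant is $O(L^2)$, gives $\Var\cC_n\les L^2/n$.

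(ii) By \eqref{eq:main}, $\PP[\max_ir_i>r]\le Cn\exp(-r^d/C)$, which gives the upper bound. For the lower bound, take $\simeq n/\log n$ disjoint balls of radius $a(\log n)^{1/d}$, with $a\ll1$. Each contains no $Y_j$ with probability at least $n^{-1/2}$, and these events are negatively correlated. So with probability tending to one, one of the balls contains no $Y_j$. By independence, with probability tending to one the concentric ball of half the radius contains some $X_i$.

(iii) Let $L\gg1$, $M=\log L$ and $h=\lfloor L^{1/20}\rfloor$. Consider the problem with $n'=(L')^d$ points, $L\le L'\le L^2$, in either geometry. We use \eqref{eq:global}, and \eqref{eq:energy} with $\rho=L^4$. By periodicity and Lemma \ref{lem:data}(b) we get, outside an event of probability $O(L^{-3p})$,
\[
F(0)=\frac{J_{B_\rho}(u)}{|B_\rho|}+O(h^{-1/8})=-\frac{\cC_{n'}}{pM^p}+O(h^{-1/8}).
\]
Since $\cC_{n'}\les L^{2p}$ always holds, $\E\cC_{n'}=-pM^pF(0)+O(L^{-\theta})$. The law of the points in $\Box$ is within $O((M\ell)^{2d}/n')$ in total variation of that of two independent Poisson processes, and $\E[m(0)^2]\les h^2$. So $F(0)$ is independent of $L'$ and of the geometry, up to $O(L^{-\theta})$. The same is then true of $\E\cC_{n'}$. Summing these errors along $L,L^2,L^4,\dots$ proves the claim.

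(iv) On the torus, the lifted matching is a stationary point process of pairs. It is cyclically monotone because it is contained in $\Gamma$. Take a subsequential limit in law as $L\to\infty$, in the vague topology. By \eqref{eq:main}, the expected number of edges longer than $r$ with an endpoint in a given unit ball is at most $C\exp(-r^d/C)$, uniformly in $L$. Hence no edge escapes to infinity, and the limit is a perfect matching of the limits of $\mu$ and $\nu$, which are independent Poisson processes. Stationarity, cyclical monotonicity and the tail bound pass to the limit.
\end{proof}

\end{document}
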